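\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\cl}{\mathrm{cl}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}

\title{On the number of matroids and the girth of a typical matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $m_n$ and $s_n$ be the numbers of matroids and of sparse paving matroids on $n$ elements. It is conjectured that $s_n/m_n\to 1$. Pendavingh and van der Pol proved that $\log m_n/\log s_n\to 1$, with an error term $O(\log^2 n/n)$. We show that
$$\frac{\log m_n}{\log s_n}=1+O\!\left(\frac1{n^2}\right).$$
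The conjecture says that almost all matroids $M$ have girth at least $r(M)$. We prove that almost all have girth at least $r(M)-1$.

It follows from our results that almost all matroids are asymmetric, as conjectured by Mayhew, Newman, Welsh and Whittle, and that almost all have connectivity $n/2-O(\sqrt n)$.
\end{abstract}

\maketitle

\section{Introduction}

A matroid of rank $r$ is \emph{paving} if none of its circuits has fewer than $r$ elements, and \emph{sparse paving} if its dual is paving as well. Following a prediction of Crapo and Rota~\cite{CR}, Mayhew, Newman, Welsh and Whittle~\cite[Conjecture 1.6]{MNWW} conjectured that almost all matroids are paving. By duality this amounts to
\begin{equation}\label{eq:conj}
\lim_{n\to\infty}s_n/m_n=1,
\end{equation}
where $m_n$ counts the matroids on $\{1,\dots,n\}$ and $s_n$ the sparse paving ones.

Put $N:=\binom{n}{\lfloor n/2\rfloor}$. A construction of Graham and Sloane~\cite{GS} and a theorem of Bansal, Pendavingh and van der Pol~\cite{BPP} give
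\begin{equation}\label{eq:bounds}
N/n\le\log s_n\le\log m_n\le(2+o(1))N/n.
\end{equation}
Pendavingh and van der Pol~\cite{PP15} bypassed the factor $2$ and showed that $\log m_n\sim\log s_n$. Their proof yields
$$\log m_n\le \log s_n+O\!\left(\frac{\log^2 n}{n^2}\,N\right),$$
which to our knowledge is still the best comparison of the two numbers. The closest structural result is due to the same authors~\cite{PP18}: almost all matroids have girth $\Omega(\log n)$. Conjecture~\eqref{eq:conj} predicts a girth of at least $r\approx n/2$.

Our main result (Theorem~\ref{thm:main}) lowers the error term by a factor $n\log^2n$:
$$\log m_n\le \log s_n+O\!\left(\frac{N}{n^3}\right).$$
Along with it we obtain the conjectured bound on the girth up to an additive $1$ (Theorem~\ref{thm:structure}):
\begin{center}
\emph{in almost all matroids $M$, every circuit has at least $r(M)-1$ elements.}
\end{center}
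We do not settle~\eqref{eq:conj} itself.

The method is as follows. The non-bases of a matroid split into connected components in the Johnson graph, and the matroid is sparse paving when these are all singletons. Any component $P$ may be replaced by a stable subset $T$ of $P$, and the result is again a matroid. We show that, unless $P$ has a very restricted shape, the number of suitable sets $T$ far exceeds the number of ways to undo the replacement. The reason is that no other non-basis is adjacent to $P$. A decoder that knows part of $P$ can therefore find the adjacent members of $T$ for free, and these reveal more of $P$. The components that survive this argument are unions of few cliques. We count the matroids that have only such components by giving each clique a weight $t$, and bounding the logarithmic derivative of the weighted count by local switchings.

Several ingredients come from earlier work. Describing the neighbourhood of a non-basis by a circuit and a cocircuit, and storing a matroid in a stable set, are the ideas of~\cite{BPP,PP15}. The decomposition into components is from~\cite{PP18}, as is the observation that matroids with many encodings must be rare. The encodings in those papers describe the whole matroid, at a cost of order $N\log^2n/n^2$ bits. Ours treats one component at a cost that depends on its size, in the manner of the Peierls argument~\cite{Pei} of statistical physics. The interpolation in $t$ is also a standard device of that subject.

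We draw three further conclusions about almost all matroids (Corollary~\ref{cor:typical}). The fraction of $r$-sets that are non-bases is $\Theta(1/n)$, and the connectivity is $n/2-O(\sqrt n)$; the corresponding bounds in~\cite{PP18} are $O(\log^3n/n)$ and $\Omega(\sqrt{\log n})$. Moreover, the automorphism group is trivial. This was conjectured in~\cite{MNWW}, and proved up to a single transposition in~\cite{PP19}.

Section 2 collects what we need about the Johnson graph and matroids. The results are proved in Section 3, and Section 4 describes what separates them from~\eqref{eq:conj}.

\section{Preliminaries}

Throughout, $E=\{1,\dots,n\}$ with $n$ sufficiently large, and $r$ is an integer with $|r-n/2|\le\sqrt n$. Thus $r,n-r\ge0.49n$ and $\binom nr=\Theta(N)$. Implied constants are absolute, and $\log$ has base $2$. A property holds for \emph{almost all} matroids if it holds for $(1-o(1))m_n$ of the matroids on $E$.

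\subsection{The Johnson graph}
Let $G$ be the graph on the $r$-subsets of $E$ in which $X$ and $X'$ are adjacent if $|X\cap X'|=r-1$. By a \emph{clique} we always mean a maximal one. It is either the set $L_Y$ of all $r$-supersets of an $(r-1)$-set $Y$, or the set $L_H$ of all $r$-subsets of an $(r+1)$-set $H$. Each clique has at least $0.49n$ vertices, and each vertex is in $n$ cliques.

The map $X\mapsto\sum_{x\in X}x \bmod n$ is a proper colouring of $G$, see~\cite{GS}. Hence any set of $u$ vertices has at least $2^{u/n}$ stable subsets.

\subsection{Matroids}
Our terminology follows~\cite{Oxley}. We write $m_{n,r}$ and $s_{n,r}$ for the numbers of matroids and of sparse paving matroids of rank $r$ on $E$. The \emph{non-bases} of such a matroid are its dependent $r$-sets. The sets of non-bases of sparse paving matroids are exactly the stable sets of $G$, see~\cite{PW,BPP}. We use the following known results, the last two only for Corollary~\ref{cor:typical}.

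\begin{theorem}\label{thm:known}
Almost all matroids $M$ on $E$ have the following properties.
\begin{enumerate}[(i)]
\item $|r(M)-n/2|\le\sqrt n$ \cite{PP15}.
\item $M$, and by duality $M^*$, has girth $\Omega(\log n)$ \cite{PP18}.
\item A fraction $\Omega(1/n)$ of the $r(M)$-sets are non-bases \cite{PP18}.
\item The automorphism group of $M$ is trivial or generated by a transposition \cite{PP19}.
\end{enumerate}
\end{theorem}

The next lemma is stated in~\cite{PP18}. We include the short proof.

\begin{lemma}\label{lem:components}
A set $K\subseteq V(G)$ is the set of non-bases of a matroid of rank $r$ if and only if each component of $G[K]$ is.
\end{lemma}
\begin{proof}
Let $K$ be the set of non-bases of $M$, and let $P$ be a component. Suppose that base exchange fails for $V(G)\setminus P$. Then there are $B,B'\notin P$ and $x\in B\setminus B'$ with $B-x+y\in P$ for all $y\in B'\setminus B$. As $B$ is adjacent to $P$, it is a basis of $M$, and the hyperplane $\cl(B-x)$ contains $B'$. The $r$-subsets of this hyperplane form a connected set of non-bases that meets $P$. So $B'\in P$, a contradiction.

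Conversely, suppose that each component is a set of non-bases. Then $K\ne V(G)$, as $G$ is connected. In a failure of base exchange for $V(G)\setminus K$, the sets $B-x+y$ would be pairwise adjacent, and so would lie in a single component, which is impossible.
\end{proof}

We call these components the \emph{components of $M$}; they should not be confused with the connected components of $M$ in the usual sense. We write $M_P$ for the matroid whose set of non-bases is $P$. Every basis of $M$ is a basis of $M_P$.

\subsection{The local structure of a component}
Let $M$ have rank $r$. A \emph{node} is a circuit $C$ with $|C|<r$ or a cocircuit $D$ with $|D|<n-r$; a set that is both counts as two nodes. Its \emph{depth} is $r-|C|$ or $n-r-|D|$, respectively. A circuit \emph{covers} the $r$-sets that contain it, and a cocircuit covers the $r$-sets disjoint from it. A circuit and a cocircuit are \emph{linked} if they are disjoint. These notions are self-dual, and we often treat only one of two dual cases.

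The sets covered by a node of $M$ form a connected set of non-bases. So they lie in one component $P$, and the node is also a node of $M_P$.

A non-basis $X$ is \emph{simple} if it has rank $r-1$. It is then covered by exactly one circuit $C(X)$ and exactly one cocircuit $D(X)$, which need not be nodes. For a node $Q$, let $\Sigma(Q)$ be the set of simple non-bases that it covers. An $r$-set is \emph{private} to $Q$ if $Q$ is the only node that covers it.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}[(i)]
\item If a non-basis is not simple, then all circuits and cocircuits that cover it are nodes. In particular, private sets are simple.
\item Any two adjacent non-bases are covered by a common node.
\item If $C$ and $D$ are linked, then some simple non-basis is covered by both.
\item If $C$ is a circuit of depth $j\ge1$, then $\Sigma(C)$ consists of the sets $C\cup J$ with $J$ an independent $j$-set of $M/C$. It is non-empty and connected in $G$, and $|\Sigma(C)|\ge|D(X)|$ for each $X\in\Sigma(C)$.
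\end{enumerate}
\end{lemma}
\begin{proof}
(i) An $r$-set of rank at most $r-2$ is neither a circuit nor a hyperplane.

(ii) By submodularity, $r_M(X\cap X')+r_M(X\cup X')\le2r-2$. So $X\cap X'$ is dependent or $X\cup X'$ is non-spanning.

(iii) Take $x\in C$, extend $C-x$ to a basis of the hyperplane $E\setminus D$, and add $x$.

(iv) The description is immediate. As $M/C$ has rank $j+1$, the sets $J$ are the bases of its truncation, so they are connected by exchanges. For a fixed $x\in X\setminus C$, all sets $X-x+y$ with $y\in D(X)$ lie in $\Sigma(C)$.
\end{proof}

\begin{lemma}\label{lem:simple}
Suppose that the set $P$ of non-bases of $M$ is connected and $|P|\ge2$. Then the set $P^\circ$ of simple non-bases is connected. Moreover, $P$ is determined by any one basis together with any set $W$ such that $P^\circ\subseteq W\subseteq P$.
\end{lemma}
\begin{proof}
For $Z\in P$, let $\Sigma_Z$ be the union of the sets $\Sigma(Q)$ over the nodes $Q$ that cover $Z$. If $Z$ is simple, these connected sets all contain $Z$. If not, then nodes of both kinds cover $Z$, and any two of opposite kinds are linked, so that their sets $\Sigma(Q)$ meet. In both cases $\Sigma_Z$ is connected. By Lemma~\ref{lem:basic}(ii), $\Sigma_Z$ meets $\Sigma_{Z'}$ when $Z$ and $Z'$ are adjacent. Hence $P^\circ=\bigcup_Z\Sigma_Z$ is connected.

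The bases form a connected set, and every non-basis adjacent to a basis is simple. So the bases form a component of $G-W$, and one basis identifies it.
\end{proof}

\section{The number of matroids}

A component $P$ is \emph{tame} if $M_P$ has at most $n/100$ nodes, all of depth $1$. A matroid is tame if all its components are. We first show that almost all matroids are tame, and then count the tame matroids.

\subsection{Replacing a component by a stable set}\label{ss:replace}
In Sections \ref{ss:replace}--\ref{ss:analysis}, $M$ is a matroid of rank $r$ whose circuits and cocircuits all have at least $72$ elements. We let $K$ be its set of non-bases, and $P$ a component of size $u\ge2$. All matroid terms refer to $M_P$, whose circuits and cocircuits also have at least $72$ elements.

A node $Q$ is \emph{heavy} if $|\Sigma(Q)|\ge n^{3/2}$, and \emph{light} otherwise.

\begin{claim}\label{cl:heavy}
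Each light node has depth less than $n^{1/8}$, and hence at least $n/3$ elements. The depths of the heavy nodes sum to at most $2un^{-11/8}$.
\end{claim}
\begin{proof}
A flat of corank $k\ge1$ misses at least $72+k-1$ elements. Choosing the set $J$ of Lemma~\ref{lem:basic}(iv) one element at a time, we find that a node $Q$ of depth $j$ has $|\Sigma(Q)|\ge\binom{72+j}{j}\ge j^{72}/72!$. If $j\ge n^{1/8}$, this is at least $jn^{3/2}$. The first statement follows, and every heavy node has depth at most $n^{-11/8}|\Sigma(Q)|$. Finally, $\sum_Q|\Sigma(Q)|\le2u$.
\end{proof}

\begin{claim}\label{cl:seeds}
There is a set $S$ of nodes, of total depth at most $14un^{-11/8}$, with the following properties. It contains all heavy nodes, and each node of depth $1$ outside $S$ has at least $n/4$ private sets or is linked to a node in $S$.
\end{claim}
\begin{proof}
Let $\mathcal D$ be the set of light nodes of depth $1$ that have fewer than $n/4$ private sets and are not linked to a heavy node. Consider a circuit $C\in\mathcal D$. At least $0.24n$ of the sets $C+y$ are not private. Each of these is covered by a cocircuit that is a node. That node is linked to $C$, so it is light, and it covers at most $n^{1/8}+1$ sets $C+y$. Hence each member of $\mathcal D$ is linked to at least $n^{3/4}$ light nodes.

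Let $\mathcal L\supseteq\mathcal D$ be the set of light nodes that are linked to a light node. By Lemma~\ref{lem:basic}(iii) and (iv), each $Q\in\mathcal L$ has $|\Sigma(Q)|\ge n/3$, so $|\mathcal L|\le6u/n$. Select each member of $\mathcal L$ independently with probability $n^{-1/2}$. Then add each member of $\mathcal D$ that is not linked to a selected node, which happens with probability at most $\exp(-n^{1/4})\le n^{-1/2}$. Some outcome has at most $12un^{-3/2}$ nodes, each of depth less than $n^{1/8}$. Let $S$ consist of these and the heavy nodes.
\end{proof}

Fix such a set $S$, and call its members \emph{seeds}. A node is \emph{rich} if it has depth $1$, is not a seed, and has at least $n/4$ private sets. Let $f$ be the number of rich nodes. Let $A$ be the set of simple non-bases that are covered by no seed and by no rich node. The circuit and cocircuit of a member of $A$ can be read off from nearby seeds.

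\begin{claim}\label{cl:recognise}
Let $X\in A$ and $x\in X\setminus C(X)$. Then $X$ has a simple neighbour $X'$ such that $D(X')$ is a seed and $D(X')\cap X=\{x\}$. The dual statement holds as well.
\end{claim}
\begin{proof}
Put $C=C(X)$ and $Y=X-x$, so that $Y$ has rank $r-2$. It suffices to find a cocircuit $D\in S$ disjoint from $Y$. Indeed, $D$ does not cover $X$, so $x\in D$, and we may take $X'=Y+y$ for any $y\notin D\cup\cl(Y)$.

The node $C$ is neither a seed nor rich. If it has depth $1$, then $C=Y$, and Claim~\ref{cl:seeds} provides $D$. Otherwise pick $x'\in Y\setminus C$, and consider the rank-$3$ matroid $M'=M_P/(Y-x')$. Its independent pairs give distinct members of $\Sigma(C)$, so there are fewer than $n^{3/2}$ of them. The cocircuit $D(X)$ is not a heavy node, so it has at least $n/3$ elements, and none of them is a loop of $M'$. Some $y\in D(X)$ is therefore in fewer than $6\sqrt n$ independent pairs. This means that $\cl(Y-x'+y)$ misses fewer than $6\sqrt n$ elements. Now $Y+y$ is a simple non-basis with $|D(Y+y)|<6\sqrt n$. By Claim~\ref{cl:heavy}, $D(Y+y)$ is heavy, and so it is a seed.
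\end{proof}

A stable set $T=T_0\cup T_1\cup T_2$ is \emph{admissible} if
\begin{itemize}
\item $T_0$ is a maximal stable set of $G[A]$;
\item $T_1$ consists of one private set of each rich node; and
\item $T_2$ consists of simple non-bases that are covered by seeds.
\end{itemize}
The three parts are determined by $T$. By Lemma~\ref{lem:basic}(ii), every non-basis adjacent to a private set of $Q$ is covered by $Q$. Hence $T_0\cup T_1$ is stable for all choices of $T_0$ and $T_1$. There are at least $(n/4)^f$ choices of $T_1$.

For any stable $T\subseteq P$, the set
$$K':=(K\setminus P)\cup T$$
is the set of non-bases of a matroid, by Lemma~\ref{lem:components}. From $K'$ and $P$ we recover $K=K'\cup P$ and $T=K'\cap P$.

\subsection{A procedure for recovering the component}
The procedure is given $K'$, one node $Q_0$ and one basis of $M_P$. It may also ask yes/no questions about $M_P$ and $S$. It maintains a set $\QQ$ of known nodes, a set $S'\subseteq \QQ\cap S$ of known seeds, and a set $W\subseteq P$. Initially $\QQ=\{Q_0\}$, $S'=\emptyset$, and $W$ consists of the sets covered by $Q_0$. Whenever a node enters $\QQ$, all sets that it covers enter $W$.

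At each step the procedure uses the first applicable rule below, breaking ties in a fixed order. It stops when no rule applies.

\begin{enumerate}[(R1)]
\item Take an $r$-set $X$ within distance $3$ of $W$, not yet treated by this rule. For each $z\in E$, ask whether $X$ is a simple non-basis such that either $C(X)\in S\setminus S'$ and $z\in X\setminus C(X)$, or $D(X)\in S\setminus S'$ and $z\notin X\cup D(X)$. Add the seeds identified by these $n$ answers to $S'$ and to $\QQ$.
\item Take an $(r-1)$-set disjoint from two cocircuits in $\QQ$, or an $(r+1)$-set containing two circuits in $\QQ$, whose clique is not contained in $W$. Add this clique to $W$.
\item Take a set $X\in K'$, not yet treated by this rule, that has a neighbour in $W$ and is not covered by a member of $S'$. Determine the nodes that cover $X$ as in Claim~\ref{cl:read} below, and add them to $\QQ$.
\item Take a clique $L$ that meets $W$, not yet treated by this rule. Ask whether $L\subseteq P$ and at least $36$ rich nodes outside $\QQ$ cover members of $L$. If so, add $L$ to $W$.
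\end{enumerate}

This is the \emph{full version}, which we use when $T$ is admissible. The \emph{short version} uses only (R1) and (R2), with some set of nodes $S^+$ in place of $S$. It ignores $K'$.

\subsection{Analysis of the procedure}\label{ss:analysis}
Rule (R2) preserves $W\subseteq P$, because an $(r-1)$-set in two hyperplanes is dependent, and dually. The following claim justifies (R3).

\begin{claim}\label{cl:read}
If $T$ is admissible and (R3) is applied to $X$, then $X\in T_0\cup T_1$. The nodes that cover $X$ can be determined without questions if $X\in T_0$, and with at most one question if $X\in T_1$.
\end{claim}
\begin{proof}
No member of $K\setminus P$ has a neighbour in $P$, so $X\in T$. As (R1) does not apply, $S'$ contains every seed that covers $X$ or a simple neighbour of $X$. In particular $X\notin T_2$. The procedure computes
\begin{align*}
C^*&=X\setminus\{x: D\cap X=\{x\}\text{ for some cocircuit }D\in S'\},\\
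D^*&=(E\setminus X)\setminus\{y: C\setminus X=\{y\}\text{ for some circuit }C\in S'\}.
\end{align*}
A circuit and a cocircuit never meet in exactly one element, so $C^*\supseteq C(X)$ and $D^*\supseteq D(X)$. If $X\in T_0$, then equality holds in both by Claim~\ref{cl:recognise}, and at least one of the two is a node by Lemma~\ref{lem:basic}(ii). If $X\in T_1$, then $X$ is covered by a single node, of depth $1$. So either equality holds in both, or $(C^*,D^*)=(X,E\setminus X)$.

Thus the procedure is done unless $(C^*,D^*)=(X,E\setminus X)$, in which case $X\in T_1$. It then takes a neighbour $X-x+y\in W$. By Lemma~\ref{lem:basic}(ii), the node that covers $X$ is the circuit $X-x$ or the cocircuit $E\setminus(X+y)$, and one question decides which.
\end{proof}

The set $W$ is always a union of cliques, and a rich node covers a clique. So if a rich node covers a member of $W$, then its private set in $T_1$ has a neighbour in $W$. In the full version it follows that
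\begin{equation}\label{eq:rich}
\text{when (R1)--(R3) do not apply, each rich node that covers a member of $W$ is in $\QQ$.}
\end{equation}

\begin{claim}\label{cl:complete}
The procedure ends with $P^\circ\subseteq W$, and hence determines $P$,
\begin{enumerate}[(i)]
\item in the short version, if the simple non-bases not covered by $S^+$ form a stable set;
\item in the full version, if $T$ is admissible.
\end{enumerate}
\end{claim}
\begin{proof}
In case (i), we use the word seed for the members of $S^+$. Suppose that $P^\circ\not\subseteq W$ at the end. As $\Sigma(Q_0)\subseteq W$, Lemma~\ref{lem:simple} gives adjacent simple non-bases $X\notin W$ and $X'\in W$. By Lemma~\ref{lem:basic}(ii) and duality, we may assume that $Y=X\cap X'$ contains a circuit $C$. Then $Y$ has rank $r-2$, and $C\notin\QQ$. By (R1), $C$ is not a seed.

By (R2), at most one cocircuit disjoint from $Y$ is in $\QQ$. Let $D$ be that cocircuit if it exists, and any cocircuit disjoint from $Y$ otherwise. For $y\in D$, the set $X_y=Y+y$ is a simple non-basis with circuit $C$. Its cocircuit $D_y$ differs from $D$, so $D_y\notin\QQ$. By (R1), $D_y$ is not a seed. We have found $|D|\ge72$ pairwise adjacent simple non-bases that are not covered by seeds. This proves (i).

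In case (ii), suppose that $X_y\in A$ for some $y\in D$. Then some $X''\in T_0$ is equal or adjacent to $X_y$. By Claim~\ref{cl:recognise}, $X''$ has a simple neighbour that is covered by a seed. That neighbour is within distance $3$ of $X'$, so it lies in $W$ by (R1). Hence (R3) was applied to $X''$. By Lemma~\ref{lem:basic}(ii), some node in $\QQ$ covers $X_y$, although neither $C$ nor $D_y$ is in $\QQ$.

So $X_y\notin A$ for all $y\in D$. By~\eqref{eq:rich}, $C$ is not rich, and therefore each $D_y$ is rich. A cocircuit of depth $1$ covers at most two members of $L_Y$. Thus at least $36$ rich nodes outside $\QQ$ cover members of $L_Y$. Since $L_Y$ meets $W$, it was treated by (R4), and since $\QQ$ only grows, the answer was yes. Then $X\in W$, a contradiction.
\end{proof}

The \emph{transcript} of a run consists of $Q_0$, the given basis, and the answers.

\begin{claim}\label{cl:transcripts}
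Given $u$ and $f$, the transcript of the full version can be encoded by one of at most
$$\Lambda_1:=2^{2n+1+f}\,n^{126un^{-11/8}+f/4}$$
values. If $S^+$ has total depth at most $5un^{-9/8}$, then the same holds for the short version with
$$\Lambda_2:=2^{2n+1}\,n^{45un^{-9/8}}.$$
\end{claim}
\begin{proof}
There are at most $2^{2n+1}$ choices for the node and the basis. Rule (R3) asks at most $f$ questions, whose answers we record separately. Since $W\subseteq P$ and $G$ has degree at most $n^2/4$, rules (R1) and (R4) together ask at most $q=un^7$ questions. Suppose that at most $m$ of these are answered yes, where $un^{-3/2}\le m\le q$. Then the number of possibilities for their positions is at most
$$\sum_{i\le m}\binom qi\le(\e q/m)^m\le n^{9m}.$$
The number of positive answers in (R1) is at most the total depth of the seeds. By~\eqref{eq:rich}, each positive answer in (R4) brings at least $36$ new rich nodes into $\QQ$ before (R4) is used again or the procedure stops. So we may take $m=14un^{-11/8}+f/36$ in the full version, and $m=5un^{-9/8}$ in the short version.
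\end{proof}

\subsection{Almost all matroids are tame}

\begin{lemma}\label{lem:gain}
Let $M$ and $P$ be as in Section~\ref{ss:replace}, and suppose that $P$ is not tame. Then there is a family $\TT$ of stable subsets of $P$ such that either
\begin{enumerate}[(i)]
\item all members of $\TT$ are admissible, and $|\TT|\ge2^{4n}\Lambda_1$; or
\item some $S^+$ of total depth at most $5un^{-9/8}$ satisfies Claim~\ref{cl:complete}(i), and $|\TT|\ge2^{4n}\Lambda_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the number of admissible sets as $(n/4)^f\Phi$, so that $\Phi\ge1$. As $n^{3/4}/8\ge\sqrt n$, conclusion (i) holds if
\begin{equation}\label{eq:gain}
\tfrac12f\log n+\log\Phi\ \ge\ 126un^{-11/8}\log n+7n.
\end{equation}

\emph{Large components.} Suppose that $u>n^{7/3}$. Take a maximal induced matching of $G[A]$, with $\nu$ edges say. Choosing one end of each edge and extending to a maximal stable set shows that $\Phi\ge2^\nu$. If $f+\nu\ge un^{-5/4}$, then~\eqref{eq:gain} holds, because $un^{-5/4}>n^{13/12}$.

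Otherwise, let $S^+$ consist of the seeds, the rich nodes, and the nodes that cover a vertex of the matching. The latter are light, so the total depth is at most
$$14un^{-11/8}+f+4\nu n^{1/8}\le5un^{-9/8}.$$
A simple non-basis that is not covered by $S^+$ lies in $A$. By Lemma~\ref{lem:basic}(ii), it is neither equal nor adjacent to a vertex of the matching. As the matching is maximal, these non-bases form a stable set. Let $\TT$ consist of all stable subsets of $P$. Then $\log|\TT|\ge u/n\ge4n+\log\Lambda_2$, so (ii) holds.

\emph{Small components.} Suppose that $u\le n^{7/3}$. The right-hand side of~\eqref{eq:gain} is at most $8n$, so it suffices to show that $f=\Omega(n)$ or $\log\Phi=\Omega(n\log n)$. Note that $|S|\le14n^{23/24}$. A node of depth at least $3$ would cover $\Omega(n^3)$ sets, so all depths are at most $2$. Hence all circuits and cocircuits have at least $n/3$ elements. By Lemma~\ref{lem:basic}(iv), there are at most $6u/n\le6n^{4/3}$ nodes, and each node $Q$ of depth $2$ has $|\Sigma(Q)|\ge n^2/18$ and is a seed. We distinguish three cases.

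First, suppose that some node has depth $2$, say a circuit $C$. Fix $T_0$ and $T_1$. Each member of the stable set $T_0\cup T_1$ lies in the clique covered by a node of depth $1$, so $|T_0\cup T_1|\le6n^{4/3}$. An $r$-set that does not contain $C$ has at most three neighbours that do. So at least $n^2/20$ members of $\Sigma(C)$ have no neighbour in $T_0\cup T_1$. Each of them has fewer than $2n$ neighbours in $\Sigma(C)$. Choosing $k=\lfloor n/100\rfloor$ of them one at a time, we find at least $(n^2/40)^k/k!\ge n^k$ possibilities for $T_2$. Hence $\Phi\ge n^k$.

Second, suppose that all nodes have depth $1$ and that some non-basis $Z$ is not simple. Then $Z-x$ is a circuit for each $x\in Z$, and $Z+y$ is a hyperplane for each $y\notin Z$. The set $Z-x+y$ is simple and is covered by both corresponding nodes, so none of these nodes has a private set. Only $o(n)$ of them are seeds. So with $k=\lfloor n/3\rfloor$, there are $k$ values of $x$ and $k$ values of $y$ for which all the sets $Z-x+y$ lie in $A$. The $k!$ bijections between these values give stable sets that extend to distinct maximal stable sets of $G[A]$. Hence $\Phi\ge k!$.

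Third, suppose that all nodes have depth $1$ and all non-bases are simple. As $P$ is not tame, there are more than $n/100$ nodes. Two linked nodes cover exactly two common sets, and other pairs of nodes cover none. So a node with fewer than $n/4$ private sets is linked to at least $n/10$ nodes. Two nodes have at most one common linked node, because two circuits of size $r-1$ in a hyperplane $H$ of size $r+1$ must have union $H$. If $\lceil\sqrt n\rceil$ nodes had fewer than $n/4$ private sets, then there would be at least $n^{3/2}/10-n>6n^{4/3}$ nodes. Hence $f\ge n/100-\sqrt n-|S|=\Omega(n)$.
\end{proof}

\begin{theorem}\label{thm:tame}
Almost all matroids are tame.
\end{theorem}
\begin{proof}
Fix $r$, and consider the matroids of rank $r$ that are not tame and whose circuits and cocircuits all have at least $72$ elements. For each of them, choose a component $P$ that is not tame and a family $\TT$ as in Lemma~\ref{lem:gain}. Divide these matroids into at most $2^{2n+1}$ classes according to $u$, $f$, and the conclusion of the lemma that holds.

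Fix a class $\mathcal M$, and let $\Lambda\in\{\Lambda_1,\Lambda_2\}$ be the corresponding bound. There are at least $2^{4n}\Lambda|\mathcal M|$ pairs $(M,T)$ with $M\in\mathcal M$ and $T\in\TT$. By Claim~\ref{cl:complete}, each pair is determined by $K'$ and a transcript. By Claim~\ref{cl:transcripts}, there are thus at most $m_{n,r}\Lambda$ pairs. Hence $|\mathcal M|\le2^{-4n}m_{n,r}$. Now sum over the classes and over $r$, and apply Theorem~\ref{thm:known}(i) and (ii).
\end{proof}

\subsection{Bounding the number of tame matroids}
Let $\PP$ be the family of all possible tame components with more than one vertex. For $P\in\PP$, let $k(P)$ be the number of nodes of $M_P$. From now on we identify a cocircuit of depth $1$ with its complementary hyperplane. A node is then an $(r-1)$-set $C$ or an $(r+1)$-set $H$, and these are linked if $C\subset H$. There are at most $2N$ possible nodes.

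All non-bases of $M_P$ are simple, since the $(r-1)$-subsets of any other non-basis would be $r>n/100$ nodes. By Lemma~\ref{lem:basic}(ii), $P$ is the union of the cliques of its nodes, and any two nodes are joined by a chain of links. Each node has at least $0.49n-2n/100\ge n/3$ private sets.

Let $\mathcal K$ be the family of sets of non-bases of tame matroids of rank $r$. For $K\in\mathcal K$, let $k(K)$ be the sum of $k(P)$ over the components $P\in\PP$ of $K$. Put
$$\Xi(t):=\sum_{K\in\mathcal K}t^{k(K)},\qquad\text{so that}\qquad\Xi(0)=s_{n,r}\quad\text{and}\quad\Xi(1)=|\mathcal K|.$$
Fix $0<t\le2$, and draw $K\in\mathcal K$ with probability $t^{k(K)}/\Xi(t)$. A set $U\subseteq V(G)$ is \emph{vacant} if no member of $K$ is in $U$ or adjacent to $U$. Let $v(U)$ be the probability of this event. By Lemma~\ref{lem:components},
\begin{equation}\label{eq:present}
\Pr[P\text{ is a component of }K]=t^{k(P)}v(P)\qquad\text{for }P\in\PP.
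\end{equation}
Adding or removing isolated vertices keeps $K$ in $\mathcal K$ and does not change its probability. The proofs of the next three lemmas rest on this fact, so their bounds are uniform in $t$.

\begin{lemma}\label{lem:rooted}
For each possible node $Q$, we have $\sum_P(n/3)^{k(P)}v(P)\le1$, where the sum is over all $P\in\PP$ that have $Q$ as a node.
\end{lemma}
\begin{proof}
Consider the triples $(P,K,T)$ in which $P$ has $Q$ as a node, $P$ is vacant for $K$, and $T$ consists of one private set of each node of $P$. The members of $T$ are isolated in $K\cup T$. It therefore suffices to show that $K\cup T$ determines the triple.

Let $H$ be a node of size $r+1$. We claim that the nodes linked to $H$ are exactly the sets $X\cap H$ with $X\in K\cup T$ and $|X\cap H|=r-1$. Each linked node arises in this way from its private set in $T$. Conversely, such an $X$ is adjacent to the two $r$-sets between $X\cap H$ and $H$, so $X\in T$. By Lemma~\ref{lem:basic}(ii), the node to which $X$ is private covers both of these sets, so it is $X\cap H$. The dual statement holds for nodes of size $r-1$. Starting from $Q$, we thus find all nodes of $P$, and then $P$, $T$ and $K$.
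\end{proof}

For a single clique, Lemma~\ref{lem:rooted} gives only a bound of order $1/n$. We improve this by a packing argument. For an $(r+1)$-set $H$, put
$$\Gamma_H:=\{X\in V(G):|X\cap H|\ge r-1\}.$$
Then $|\Gamma_H|\le n^3$, and $L_H$ is vacant if and only if $K\cap\Gamma_H=\emptyset$.

\begin{lemma}\label{lem:clique}
Every clique $L$ has $v(L)=O(n^{-3})$.
\end{lemma}
\begin{proof}
Call an $(r+1)$-set $H$ a \emph{cage} for $X$ if $X\subset H$ and $K\cap\Gamma_H=\{X\}$. Then $X$ is isolated, so $H$ is a cage with probability $(r+1)v(L_H)$. By duality, it suffices to show that this probability is $O(n^{-2})$ for a fixed $H$.

The \emph{faces} of a cage $H$ for $X$ are the $\binom r2$ subsets of $H$ of size $r-1$ that are not contained in $X$. A face $Y$ is \emph{shared} if it is contained in another cage $H'$. In that case $H\cap H'=Y$. Indeed, $|H\cap H'|=r$ would give $X\in\Gamma_{H'}$, and then $X=H\cap H'\supset Y$. Call a cage \emph{bad} if more than half of its faces are shared. An unshared face lies in only one cage, so at most $2\binom n{r-1}/\binom r2$ cages are not bad. By symmetry, the probability that $H$ is such a cage is $O(n^{-2})$.

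Let $\beta$ be the maximum, over $Z\in\Gamma_H$, of the number of cages for $Z$. We show that
\begin{equation}\label{eq:beta}
\EE\beta^3=O(n).
\end{equation}
Put $\ell=\lceil n^{1/3}\rceil$, and fix $Z$ and distinct $y_1,\dots,y_\ell\notin Z$. If each $Z+y_i$ is a cage for $Z$, then we may replace $Z$ by the isolated vertices $Z-x_i+y_i$, for any distinct $x_1,\dots,x_\ell\in Z$. There are at least $(n/3)^\ell$ choices, and the result determines both the choice and $K$. So this event has probability at most $(3/n)^\ell$. Hence
$$\Pr[\beta\ge\ell]\le n^3\binom n\ell(3/n)^\ell\le n^33^\ell/\ell!\le n^{-3}.$$
As $\beta\le n$, this gives~\eqref{eq:beta}.

Now suppose that $H$ is a bad cage. It has $\Omega(n^6)$ triples $\{Y_1,Y_2,Y_3\}$ of shared faces such that the pairs $H\setminus Y_i$ are disjoint. Given such a triple, choose cages $H_i$ with $H\cap H_i=Y_i$, say for $X_i$, and choose $r$-sets $Z_i$ with $Y_i\subset Z_i\subset H_i$. For $i\ne j$ we have $|H_i\cap H_j|\le r-1$ and $|Z_j\cap H_i|\le r-2$. So the $X_i$ are distinct, and $Z_j\notin\Gamma_{H_i}$. Let $K''$ arise from $K$ by replacing each $X_i$ with $Z_i$. In $K''$, each $H_i$ is a cage for $Z_i$, and so $K''$ has the same probability as $K$.

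The $Z_i$ are the members of $K''$ that meet $H$ in exactly $r-1$ elements, and $Y_i=Z_i\cap H$. To recover $K$ from $K''$, it remains to specify each $H_i$, in at most $\beta(K'')$ ways, and each $X_i\subset H_i$, in at most $n$ ways. Therefore
$$\Omega(n^6)\cdot\Pr[H\text{ is a bad cage}]\le n^3\,\EE\beta^3=O(n^4).\qedhere$$
\end{proof}

\begin{lemma}\label{lem:sum}
$\sum_{P\in\PP}k(P)^2\,2^{k(P)}v(P)=O(N/n^3)$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:clique} bounds the terms with $k(P)=1$. For $k\ge3$ we have $k^22^k=O(n^{-3})(n/3)^k$, so Lemma~\ref{lem:rooted}, summed over $Q$, bounds the terms with $k(P)\ge3$.

If $k(P)=2$, then $P=L_C\cup L_H$ with $C\subset H$. Fix $H$, and let $a$ be the number of $(r-1)$-sets $C\subset H$ for which $L_C\cup L_H$ is vacant. Given three such sets $C_i$, we may add the isolated vertices $C_i+y_i$ to $K$, for any distinct $y_1,y_2,y_3\notin H$. They are recovered from the result as its members in $\Gamma_H$. Hence $\EE\binom a3\le(3/n)^3$. Now $a\le2+\binom a3$, and $a=0$ unless $L_H$ is vacant. So
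$$\EE a\le2v(L_H)+27n^{-3}=O(n^{-3}).$$
Summing over $H$ completes the proof.
\end{proof}

By~\eqref{eq:present} and Lemma~\ref{lem:sum}, for all $0<t\le2$,
\begin{equation}\label{eq:derivative}
\frac{d}{dt}\ln\Xi(t)=\frac{\EE\,k(K)}{t}=\sum_{P\in\PP}k(P)\,t^{k(P)-1}v(P)=O(N/n^3).
\end{equation}

\begin{theorem}\label{thm:main}
As $n\to\infty$,
$$\log m_n\le\log s_n+O\!\left(\frac1{n^3}\binom n{\lfloor n/2\rfloor}\right),\qquad\text{and hence}\qquad\frac{\log m_n}{\log s_n}=1+O(n^{-2}).$$
\end{theorem}
\begin{proof}
Integrating~\eqref{eq:derivative} from $0$ to $1$ shows that there are at most $s_{n,r}2^{O(N/n^3)}$ tame matroids of rank $r$. We sum over all $r$ with $|r-n/2|\le\sqrt n$. Theorems~\ref{thm:known}(i) and~\ref{thm:tame} then give $(1-o(1))m_n\le s_n2^{O(N/n^3)}$. The second statement follows from~\eqref{eq:bounds}.
\end{proof}

\subsection{The structure of a typical matroid}

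\begin{theorem}\label{thm:structure}
Almost all matroids $M$ on $E$ have the following properties, where $r=r(M)$.
\begin{enumerate}[(i)]
\item Every circuit has at least $r-1$ elements, every hyperplane has at most $r+1$ elements, and every $r$-set has rank at least $r-1$.
\item The number of circuits of size $r-1$ and hyperplanes of size $r+1$ is $O(N/n^3)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Each node of $M$ is a node of some $M_P$. So in a tame matroid all nodes have depth $1$, and an $r$-set of rank less than $r-1$ would give $r$ nodes in one component. Thus (i) follows from Theorem~\ref{thm:tame}. For uniformly random $K\in\mathcal K$, we have $\EE\,2^{k(K)}=\Xi(2)/\Xi(1)\le2^{cN/n^3}$ for some constant $c>0$, by~\eqref{eq:derivative}. By Markov's inequality, $k(K)\le2cN/n^3$ with probability $1-o(1)$. This gives (ii).
\end{proof}

\begin{corollary}\label{cor:typical}
Almost all matroids $M$ on $E$ have the following properties, where $r=r(M)$.
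\begin{enumerate}[(i)]
\item $M$ has $\Theta(N/n)$ circuit-hyperplanes and $O(N/n^2)$ other non-bases.
\item The Tutte connectivity of $M$ is at least $\min\{r,n-r\}-2\ge n/2-\sqrt n-2$.
\item $M$ has no non-trivial automorphism.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) A non-basis that is not a circuit-hyperplane is covered by a node, so there are $O(N/n^2)$ of these by Theorem~\ref{thm:structure}. No two circuit-hyperplanes share an $(r-1)$-subset, so there are at most $N/r$ of them. The lower bound now follows from Theorem~\ref{thm:known}(iii).

(ii) Put $\rho=\min\{r,n-r\}$ and $\lambda(X)=r_M(X)+r_{M^*}(X)-|X|$, and let $|X|\le n/2$. We apply Theorem~\ref{thm:structure}(i), which is a self-dual property. If $|X|\le\rho-2$, then $X$ is independent and coindependent, so $\lambda(X)=|X|$. Otherwise $\lambda(X)\ge\min\{|X|,\rho\}-2\ge\rho-3$. Hence there is no $k$-separation with $k<\rho-2$.

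(iii) By Theorem~\ref{thm:known}(iv), it suffices to exclude transpositions. We extend the switching that is used in~\cite{PP19} for sparse paving matroids. Let $K\in\mathcal K$ be uniformly random. By~\eqref{eq:present}, Lemma~\ref{lem:sum} and Markov's inequality, with probability $1-o(1)$ the components of $K$ satisfy
\begin{equation}\label{eq:squares}
\sum_Pk(P)^2\le Nn^{-5/2}.
\end{equation}
Fix a transposition $(x\,y)$. Let $U$ consist of the $r$-sets that contain exactly one of $x$ and $y$, so that $|U|=\Theta(N)$. Suppose that $K$ satisfies~\eqref{eq:squares} and is invariant under $(x\,y)$. Each member of $U$ is adjacent to its image, so $K$ has no isolated vertex in $U$.

For $X\in U$, form $K_X\in\mathcal K$ by deleting all components that contain $X$ or a neighbour of $X$, and then adding $X$. A component $P\in\PP$ is deleted for at most $k(P)n^3$ choices of $X$. So by~\eqref{eq:squares}, for at least half of all $X\in U$ the deleted components have $O(\sqrt n)$ nodes in total.

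Each $K_X$ arises from at most $n^{O(\sqrt n)}$ such pairs $(K,X)$. Indeed, $X$ is the only isolated vertex of $K_X$ in $U$. The neighbours of $X$ outside $U$ lie in two cliques, which leaves at most $n^2$ possibilities for the deleted isolated vertices. The deleted nodes can be listed so that each one is linked to an earlier one or has its clique within distance $1$ of $X$. This leaves $n^{O(1)}$ possibilities for each node.

Hence the probability that $K$ satisfies~\eqref{eq:squares} and is invariant under $(x\,y)$ is at most $n^{O(\sqrt n)}/N=o(n^{-2})$. A union bound over the transpositions and Theorem~\ref{thm:tame} complete the proof.
\end{proof}

\section{Some remaining problems}

\subsection{Hyperplanes with $r+1$ elements}
By Theorem~\ref{thm:structure} and duality, conjecture~\eqref{eq:conj} is now equivalent to the statement that almost no matroid $M$ has a hyperplane with exactly $r(M)+1$ elements. This case leads to a question about stable sets alone. Let $p_{n,r}$ be the probability that a uniformly random stable set of $G$ is disjoint from a given $\Gamma_H$. Adding $L_H$ to such a stable set gives the non-bases of a matroid, so
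$$\frac{m_{n,r}}{s_{n,r}}\ge1+\binom n{r+1}p_{n,r}.$$
Thus $m_{n,r}\sim s_{n,r}$ requires $p_{n,r}=o(1/N)$. Aliabadi~\cite{Ali} has asked for estimates of $p_{n,r}$. Letting $t\to0$ in Lemma~\ref{lem:clique} gives $p_{n,r}=O(n^{-3})$, and we know no better upper bound.

\subsection{The exponent $3$}
The following heuristic suggests that local switchings will not improve Theorem~\ref{thm:main}. There is room in $G$ for on the order of $N/n^2$ pairwise non-adjacent cliques $L_H$. Suppose that a typical stable set leaves the surroundings of that many cliques empty. Each of them can then be filled in $r+2$ ways in a sparse paving matroid, and in $r+3$ ways in a general matroid. This would contribute a factor $2^{\Theta(N/n^3)}$ to $m_{n,r}/s_{n,r}$. We do not expect typical stable sets to look like this. Ruling it out seems to require global information about large stable sets of the Johnson graph, and at present even the constant in~\eqref{eq:bounds} is unknown.

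\end{document}
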